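\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\hin}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\overline{Ric}}
\DeclareMathOperator{\ind}{ind}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{eg}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Betti numbers and Morse index]{Betti numbers and Morse index of minimal hypersurfaces in dimensions seven and eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42; 53A10; 58J50}
\keywords{Minimal hypersurface, Morse index, Betti number, Hodge Laplacian}

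\begin{abstract}
Ambrozio, Carlotto and Sharp predicted that, in a closed manifold $\bar M$ of positive Ricci curvature, the Morse index of a closed embedded minimal hypersurface $M$ bounds the sum of all its Betti numbers linearly. We prove this for $4\le\dim\bar M\le8$, over every field and with no assumption on the area. The main cases are dimension seven, the last one in which stable hypersurfaces are regular, and dimension eight, where they are not. Up to dimension seven we show that the index is comparable to the total curvature. As an application, we bound the eigenvalues of the Hodge-Laplacian from below in every degree, without any pinching condition. In dimension eight we prove a weak $L^7$ curvature estimate, and construct a Morse function whose number of critical points is at most linear in the index.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a smooth closed minimal hypersurface of a closed Riemannian manifold $\bar M^{n+1}$, with shape operator $A$ and area $\abs M$. For $0\le p\le n$, write $\lambda_{1,p}\le\lambda_{2,p}\le\cdots$ for the eigenvalues of the Hodge-Laplacian on $p$-forms. Exactly $b_p(M)$ of them vanish. If $A$ is small, the Bochner method bounds these eigenvalues from below. The following is a special case of a theorem of Savo, which Cui-Sun extended to all codimensions.

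\begin{known}[Savo \cite{Sav14}, Cui-Sun \cite{CS}]
If the curvature operator of $\bar M$ is at least $c$ and $1\le p\le n/2$, then
$$\lambda_{1,p}\ge p(n-p+1)\min_M\Big(c-\frac1n\abs A^2\Big).$$
\end{known}

In particular, $M$ has the real homology of a sphere in degrees $1,\dots,n-1$ when it is orientable and $\abs A^2<nc$. Few minimal hypersurfaces are pinched, and one would like to control the topology and the spectrum of the others. Variational constructions give no pointwise information on $A$. They do control the Morse index $\ind(M)$, the number of negative directions of the second variation
$$\int_M\abs{\nabla f}^2-\big(\abs A^2+\Ric(\nu,\nu)\big)\abs f^2$$
on sections $f$ of the normal bundle.

Schoen and Marques-Neves conjectured that $b_1(M)\le C\ind(M)$ if $\Ric>0$ and $M$ is embedded, with $C$ depending only on $\bar M$. Ambrozio-Carlotto-Sharp \cite[Introduction]{ACS} went further and predicted that
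\begin{equation}\label{conj}
\sum_{p=0}^nb_p(M)\le C\ind(M).
\end{equation}
Bounds for $b_1$ in special ambient spaces were obtained from harmonic one-forms by Ros \cite{Ros}, Savo \cite{Sav10}, Ambrozio-Carlotto-Sharp \cite{ACS} and Gorodski-Mendes-Radeschi \cite{GMR}. For forms of degree $2\le p\le n-2$ this method leaves uncontrolled terms in $A$, even in the round sphere. The case $n=2$ was recently settled by Caniato \cite{Can}. For general metrics in higher dimensions, the closest result assumes an area bound.

\begin{known}[Song \cite{Song}]\label{song}
Let $2\le n\le6$. If $M$ is embedded and $\abs M\le a$, then $\sum_pb_p(M;\mathbb F)\le C(\bar M,a)(1+\ind(M))$ for every field $\mathbb F$.
\end{known}

For $n=7$, the curvature estimates behind Theorem \ref{song} fail because of the Simons cone, and Song conjectured that there are counterexamples in high dimensions. Edelen \cite{Ede} proved that for $n=7$, bounds on both area and index leave finitely many diffeomorphism types. This extends work of Chodosh-Ketover-Maximo \cite{CKM}, and gives no rate.

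Our main theorem proves \eqref{conj} up to and including this first singular dimension.

\begin{theorem}\label{main}
Let $\bar M^{n+1}$ be closed with $\Ric>0$, and let $3\le n\le7$. There is a constant $C=C(\bar M)$ such that every smooth closed embedded minimal hypersurface $M\subset\bar M$ has a Morse function with at most $C(1+\ind(M))$ critical points. In particular, for every field $\mathbb F$,
$$\sum_{p=0}^nb_p(M;\mathbb F)\le C(1+\ind(M)).$$
\end{theorem}

The proof also determines how much curvature a given index allows.

\begin{theorem}\label{curv}
Under the assumptions of Theorem \ref{main}, the following hold.
\begin{itemize}
\item[(i)] If $n\le6$, then
$$C^{-1}(1+\ind(M))\le\int_M(1+\abs A^2)^{n/2}\le C(1+\ind(M)).$$
\item[(ii)] If $n=7$, then $\abs{\{\abs A>t\}}\le C(1+\ind(M))\,t^{-7}$ for all $t>0$.
\end{itemize}
\end{theorem}

As an application, we get an eigenvalue estimate of the order of Weyl's law.

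\begin{cor}\label{eigen}
If moreover $n\le6$, then for all $0\le p\le n$ and all $k\ge C(1+\ind(M))$,
$$\lambda_{k,p}\ge C^{-1}\big(k/\abs M\big)^{2/n}.$$
\end{cor}

\begin{rem}
(i) A two-sided $M$ has $\ind(M)\ge1$, so that \eqref{conj} holds as written. For one-sided $M$ the additive constant is necessary (see the Appendix).

(ii) The constants are not explicit. We make no claim for $n\ge8$, or for immersed or singular hypersurfaces.
\end{rem}

The integral estimates of Schoen-Simon-Yau \cite{SSY} reach the exponent $n$ only for $n\le5$. The theory of Schoen-Simon \cite{SS} covers $n=6,7$, but it needs a bound on the number of sheets, and we have none. We obtain such a bound in all but $C(1+\ind(M))$ of the balls, of all radii, in which $M$ is curved. First, we measure the gap between sheets by an approximate supersolution of the Jacobi equation. Dividing the Schoen-Simon-Yau integrand by this gap moves the admissible exponents past $7$, and this limits the number of curved sheets. Second, a half-space theorem shows that a curved stable sheet has no flat sheets near it.

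The gap function is a modification of the inscribed radius of Andrews \cite{And} and Brendle \cite{Bre}. A separation function was also used as a supersolution by Bamler-Kleiner \cite{BK}. Our treatment of conical regions uses ideas from Cheeger-Naber \cite{CN}, Song \cite{Song} and Edelen \cite{Ede}.

Section 2 collects standard facts. Section 3 constructs the gap function, which already gives the curvature bound for $n\le5$. Section 4 contains the weighted estimate, and Section 5 the half-space theorem and the bound on the number of sheets. The main results are proved in Section 6. Two examples are given in the Appendix.

\section{Preliminaries}

From now on $3\le n\le7$, $\Ric\ge\kappa>0$, and $M$ is closed, embedded and minimal. We scale $\bar M$ so that its injectivity radius exceeds $10$. Balls $B_r(y)$ are ambient balls, $\abs U$ is the area of $U\cap M$, and $\Delta$ is the trace of the Hessian on $M$. Constants $C,c$ depend on $\bar M$ and on parameters already fixed, but never on $M$. Set
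$$I=1+\ind(M),\qquad u=(1+\abs A^2)^{1/2},\qquad X=\nabla\log u,\qquad 2^*=\frac{2n}{n-2}.$$

Since $M$ is embedded, it is two-sided in each ball of radius $1$. If an open subset $U$ of $M$ in such a ball is stable, then
\begin{equation}\label{stab}
\int u^2f^2\le\int\abs{\nabla f}^2+Cf^2
\end{equation}
for Lipschitz $f$ vanishing outside $U$. Fewer than $I$ disjoint open sets can be unstable.

Put $\beta=4/15$, so that $1/4<\beta<2/n$. Simons' identity and the refined Kato inequality \cite{SSY} give $\hin A{\Delta A}\ge-\abs A^4-Cu^2$ and $\abs{\nabla A}^2\ge(1+\beta)\abs{\nabla\abs A}^2-C$. Hence
\begin{equation}\label{simons0}
u\Delta u\ge\beta\abs{\nabla u}^2-u^4-Cu^2.
\end{equation}
Equivalently, for every Lipschitz $\Psi\ge0$,
\begin{equation}\label{simons}
\int\hin{\nabla\Psi}X+(\beta-1)\Psi\abs X^2\le\int\Psi(u^2+C).
\end{equation}
We fix an isometric embedding of $\bar M$ in some $\R^m$. The Michael-Simon inequality \cite{MS} then gives
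\begin{equation}\label{sob}
\norm f_{2^*}^2\le C\int\abs{\nabla f}^2+f^2.
\end{equation}
For a suitable $C$, the density $\Theta(y,r)=e^{Cr}r^{-n}\abs{B_r(y)}$ is nondecreasing in $r\le1$.

Finally, we need the following consequence of the regularity and compactness theorems of Schoen-Simon.

\begin{known}[Schoen-Simon \cite{SS}]\label{ss}
Let $S\subset\R^{n+1}$ be closed with $\mathcal H^{n-2}(S)=0$. Let $V$ be a two-sided stable minimal hypersurface, properly embedded in $\R^{n+1}\setminus S$, with area at most $\Theta_0R^n$ in every ball of radius $R$. If $n=6$, then $V$ is totally geodesic. If $n=7$ and $\overline V$ is a cone with vertex $0$, then $\overline V$ is smooth away from $0$ and $\abs A\le C(\Theta_0)/\abs x$.
\end{known}

\section{The gap between sheets}

\begin{lem}\label{gap}
For each $\eps\in(0,1)$ there is $\delta=\delta(\eps,\bar M)\in(0,1/3)$ such that $M$ carries a function $w:M\to(0,\infty]$ with the following properties.
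\begin{itemize}
\item[(i)] $\min\{wu,2\delta\}$ is positive and Lipschitz.
\item[(ii)] $\abs{\{w\ge t\}\cap B_R(y)}\le Ct^n(1+R/t)^{n+1}$ for all $0<t\le1$ and $R>0$.
\item[(iii)] On $\{wu<2\delta\}$, in the sense of distributions,
$$\Delta\log w+(1-\eps)\abs{\nabla\log w}^2+\abs A^2+\Ric(\nu,\nu)\le\eps u^2.$$
\end{itemize}
\end{lem}

\begin{proof}
The inscribed radius satisfies a similar inequality, but with the wrong sign in front of $\abs A^2$. We correct the sign by slightly flattening the top of the inscribed ball.

Fix a smooth convex function $g$ with $g=1/2$ on $[0,1/4]$, $g'>0$ on $(1/4,\infty)$, and $g(t)=t$ for $t\ge3/4$. We will choose $\tau$ small, and then $\delta\ll\tau$. For a unit vector $\nu$ and a vector $\xi$ with $z=\hin\xi\nu\ne0$, set
$$q=\xi/z-\nu,\qquad G(q)=\log\big(1+\tau^2g(\abs q^2/\tau^2)\big),\qquad N(\xi,\nu)=\abs ze^{G(q)}.$$
Put $N=\infty$ if $z=0$. Then $N$ is even in $\nu$, homogeneous of degree one in $\xi$, and
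$$\abs\xi^2/\abs z\le N\le2\abs\xi^2/\abs z,$$
with equality on the left when $\abs q\ge\tau$. Define
$$w(x)=\inf\{N(\exp_x^{-1}y,\nu(x)):\ y\in M,\ 0<d(x,y)\le1\},$$
where $\exp$ and $d$ refer to $\bar M$.

(i) Fix $x_0$. For $x,y\in M$ close to $x_0$ we have $\abs z\le u(x_0)d(x,y)^2$, because $M$ is embedded. So $N\ge1/u(x_0)$ for these pairs. Near $x_0$, the function $\min\{w,3\delta/u(x_0)\}$ is therefore the minimum of a compact family of smooth positive functions. This proves (i). It also shows that on $\{wu<2\delta\}$ the infimum is attained and $\log w$ is locally semiconcave.

(ii) If $w(x)\ge t$, then $\abs z\le2d(x,y)^2/t$ for all nearby $y\in M$. Use normal coordinates in a ball of radius $ct$, and divide $\{w\ge t\}$ into boundedly many parts on which $\nu$ is nearly constant. Each part is a Lipschitz graph, of area at most $Ct^n$. Now cover $B_R(y)$ by such balls.

(iii) Let $w(x)u(x)<2\delta$. By semiconcavity, it suffices to find a smooth $\phi\ge\log w$ near $x$, with equality at $x$, such that at $x$
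\begin{equation}\label{barrier}
\Delta\phi+\abs{\nabla\phi}^2+\abs A^2+\Ric(\nu,\nu)\le C\tau(\abs{\nabla\phi}^2+u^2),
\end{equation}
with $C$ independent of $\tau$.

Let $y$ attain the infimum, put $\xi=\exp_x^{-1}y$ and $d=\abs\xi$, and choose $\nu$ so that $z>0$. Then
\begin{equation}\label{small}
d\le d^2/z<2\delta/u.
\end{equation}
Choose an orthonormal basis $e_i$ of $T_xM$ with $\xi=d(\sin\alpha\,e_1+\cos\alpha\,\nu)$, where $0\le\alpha<\pi/2$. Denote derivatives of $N$ in $\xi$ by primes. The gradient $N'$ is a positive multiple of $\sin\gamma\,e_1+\cos\gamma\,\nu$ for some $\gamma\in[0,\pi)$, and $\gamma=0$ exactly when $\abs q\le\tau/2$. Put $\mathbf b=(\cos\gamma-1)e_1-\sin\gamma\,\nu$. Then
\begin{equation}\label{model}
\frac{\abs{N'(\mathbf b)}}N\ge\frac{\abs{\mathbf b}}{2d},\qquad
\frac{\abs{N''(\mathbf b,\mathbf b)}}N\le C\tau^2\frac{\abs{\mathbf b}^2}{d^2},\qquad
\frac{\abs{\hin{\mathbf b}\nu}}z\le\frac Cd.
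\end{equation}
Indeed, if $\abs q\ge\tau$, then $\gamma=2\alpha$ and $\mathbf b$ is parallel to $\xi$, so \eqref{model} follows from homogeneity. If $\abs q\le\tau$, then $\alpha,\gamma\le3\tau$ and $\abs{N'(\mathbf b)}=\abs{N'}\sin\gamma\ge N\sin\gamma/d$. In this case also $\abs{N''}\le C/d$, $N''(\xi,\cdot)=0$, and $\mathbf b$ makes an angle $O(\tau)$ with the line $\R\xi$.

Identify $T_y\bar M$ with $T_x\bar M$ by parallel transport. Since $y$ is a minimum point, $T_yM$ is within $O(d^2)$ of $(N')^\perp$. It thus has an orthonormal basis $e_i'=e_i+\mathbf b_i+O(d^2)$, where $\mathbf b_1=\mathbf b$ and $\mathbf b_i=0$ for $i>1$. Move $x$ and $y$ simultaneously, using the normal coordinates of $M$ given by these two bases. Let $\phi$ be the resulting value of $\log N$. Denote covariant derivatives of $\xi$ and $\nu$ along the coordinate axes by subscripts. Then
\begin{gather*}
\xi_i=\mathbf b_i+O(d^2),\qquad\nu_i=-Ae_i,\\
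\sum\xi_{ii}=O(d),\qquad\sum\nu_{ii}=-\abs A^2\nu+T,\\
\Big\langle\sum\xi_{ii},\xi\Big\rangle=-\sum\bar R(e_i,\xi,e_i,\xi)+O(d^2\abs{\mathbf b}+d^3).
\end{gather*}
Here $T$ is tangent to $M$ and bounded, by the Codazzi equation. The accelerations of the coordinate axes at $x$ and at $y$ sum to zero by minimality, so they do not contribute. The last line is the second variation formula for $\abs\xi^2/2$.

Choose $\tau_1\in(\tau/2,\tau)$ so that the Hessian of $G$ has norm at most $\tau$ on $\{\abs q\le\tau_1\}$. Its gradient has norm at most $2\tau$ there.

\emph{Case 1: $\abs q\le\tau_1$.} Put $\mu=\abs{\mathbf b}/d+u$. The tangential parts of $\xi$ and $\mathbf b$ are $O(\tau d)$ and $O(\tau\abs{\mathbf b})$. Differentiating $z=\hin\xi\nu$ gives
$$\frac{z_i}z=\frac{\hin{\mathbf b_i}\nu}z+O(\tau\mu),\qquad
\frac{\Delta z}z=-\abs A^2-\Ric(\nu,\nu)+O(\tau\mu^2).$$
Also $q_i=O(\mu)$ and $\sum q_{ii}=O(\mu^2)$. So $G(q)$ has gradient $O(\tau\mu)$ and Laplacian $O(\tau\mu^2)$. Since $\phi=\log z+G(q)$, the left side of \eqref{barrier} is $O(\tau\mu^2)$. Moreover $\abs{\nabla\phi}\ge\abs{\mathbf b}/(2d)-C\tau\mu$, so $\mu\le C(\abs{\nabla\phi}+u)$. This gives \eqref{barrier}.

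\emph{Case 2: $\abs q\ge\tau_1$.} Now $\abs{\mathbf b}\ge c(\tau)>0$. By \eqref{small},
$$\frac{z_i}z=\frac{\hin{\mathbf b_i}\nu}z+O\Big(\frac\delta d\Big),\qquad\frac{\Delta z}z=O\Big(\frac\delta{d^2}\Big).$$
Also $(d^2)_i=2\hin\xi{\mathbf b_i}+O(d^3)$ and $\Delta d^2=2\abs{\mathbf b}^2+O(d^2)$. As a function of $\log z$ and $\log d$, the function $\log N$ has first and second derivatives bounded in terms of $\tau$. Therefore
$$\nabla\phi=\frac{N'(\mathbf b)}Ne_1+O_\tau\Big(\frac\delta d\Big),\qquad
\Delta\phi+\abs{\nabla\phi}^2=\frac{N''(\mathbf b,\mathbf b)}N+O_\tau\Big(\frac\delta{d^2}\Big).$$
Since $u^2\le4\delta^2/d^2$, inequality \eqref{barrier} follows from \eqref{model} when $\delta$ is small.
\end{proof}

We fix $\eps\le\kappa/2$, smaller than a numerical constant determined by the proofs of Lemma \ref{ssy} and Proposition \ref{heavy}. Put
$$v=\min\{1,wu/\delta\},\qquad Y=\nabla\log w.$$
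Thus $v$ is small where the gap is small compared with the radius of curvature, and $\nabla\log v=X+Y$ on $\{v<1\}$. For Lipschitz $\Psi\ge0$ with compact support in $\{wu<2\delta\}$, Lemma \ref{gap} gives
\begin{equation}\label{weak}
\int-\hin{\nabla\Psi}Y+\Psi\Big((1-\eps)\abs Y^2+\max\Big\{(1-\eps)u^2-1,\frac\kappa2\Big\}\Big)\le0.
\end{equation}

\begin{lem}\label{almost}
There is a set $\mathcal U\subset M$ with $\int_{\mathcal U}u^n\le CI$ such that, for all Lipschitz $f$,
$$\int u^2f^2\le(1+4\eps)\int\abs{\nabla f}^2+\eps\int\abs X^2f^2+C\int f^2+2\int_{\mathcal U}u^2f^2.$$
\end{lem}

\begin{proof}
If $f$ vanishes on $\{v=1\}$, then \eqref{weak} with $\Psi=f^2$ gives
\begin{equation}\label{thin}
\int u^2f^2\le(1-\eps)^{-2}\int\abs{\nabla f}^2+C\int f^2.
\end{equation}
For general $f$ take $\Psi=f^2\zeta(wu/\delta)$, where $\zeta$ decreases from $1$ to $0$ on $[1,3/2]$. Since $\hin{X+Y}Y\ge-\abs X^2/4$, we get
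\begin{equation}\label{cacc}
\int\abs{\nabla\log v}^2f^2\le C\int\abs{\nabla f}^2+\abs X^2f^2.
\end{equation}

Let $L$ be large and $\vartheta=\min\{\pi/2,\abs{\log v}/L\}$. Choose functions $\chi_j$ of $\log u$, for $j\ge0$, supported in $U_j=\{\abs{\log u-jL}<L\}$, with $\sum\chi_j^2=1$ and $\sum\abs{\nabla\chi_j}^2\le CL^{-2}\abs X^2$. For each $j$, cover $\bar M$ with bounded overlap by balls $B_{jk}$ of radius $s_j=\min\{1,Le^{(1-j)L}\}$. Choose $\zeta_{jk}$ supported in $B_{jk}$ with $\sum_k\zeta_{jk}^2=1$ and $\sum_k\abs{\nabla\zeta_{jk}}^2\le Cs_j^{-2}$. On $U_j$ we have $s_j^{-2}\le1+u^2/L^2$.

Split $f$ into the pieces $f\sin\vartheta$ and $f\chi_j\zeta_{jk}\cos\vartheta$. Their squares sum to $f^2$. By \eqref{cacc}, their Dirichlet integrals sum to at most
$$\int\abs{\nabla f}^2+CL^{-2}\int\big(\abs{\nabla f}^2+\abs X^2f^2+u^2f^2\big)+C\int f^2.$$
The first piece satisfies \eqref{thin}. Each other piece vanishes outside $\Omega_{jk}=U_j\cap B_{jk}\cap\{v>e^{-2L}\}$, and satisfies \eqref{stab} if this set is stable. Let $\mathcal U$ be the union of the unstable $\Omega_{jk}$. For large $L$ the stated inequality follows.

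The sets $\Omega_{jk}$ split into boundedly many disjoint families, according to the parity of $j$ and a colouring of the balls. So at most $CI$ of them are unstable. Finally, $\int_{\Omega_{jk}}u^n\le C(L)$ by Lemma \ref{gap}(ii).
\end{proof}

\begin{lem}\label{ssy}
There is $L_0$ with the following property. Suppose that $\omega>0$ is Lipschitz and $\abs{\nabla\log\omega-pX}\le u/L_0$ for a measurable function $p:M\to[3,8]$. Then
\begin{gather}
\int\omega u^{-2}\abs X^2\le C\int\omega,\label{ssy1}\\
\int\omega\le C\int_{\{p>5\}}\omega u^{-2}\abs X^2+C\int\omega u^{-2}+C\int_{\mathcal U}\omega.\label{ssy2}
\end{gather}
\end{lem}

\begin{proof}
Put $f^2=\omega u^{-2}$. Then \eqref{simons} with $\Psi=f^2$ gives
$$\int(p-3+\beta)f^2\abs X^2\le\int f^2\big(u^2+C+L_0^{-1}u\abs X\big),$$
and hence \eqref{ssy1}. To this inequality add $1+\eps$ times the inequality of Lemma \ref{almost}. Up to errors $O(\eps+L_0^{-1})$, the coefficient of $f^2\abs X^2$ on the left becomes
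$$p-3+\beta-\tfrac14(p-2)^2=\beta-\tfrac14(p-4)^2.$$
This is at least $1/60$ where $p\le5$. The coefficient of $f^2u^2$ is $\eps-O(L_0^{-1})$. This proves \eqref{ssy2}.
\end{proof}

\begin{prop}\label{low}
We have $\int u/v\le CI$, and $\int u^p\le CI$ for $3\le p\le\min\{n,5\}$.
\end{prop}

\begin{proof}
By \eqref{ssy2} with $\omega=u^p$ and Young's inequality, $\int u^p\le C(I+\abs M)$. Next take $\Psi=u/v-u$ in \eqref{weak}. On $\{v<1\}$ we have $\Psi=\delta/w-u$, so
$$-\hin{\nabla\Psi}Y=(u/v)\abs Y^2+u\hin XY\ge-u\abs X^2/4.$$
Hence $\int\Psi\le C\int u\abs X^2\le C\int u^3$ by \eqref{ssy1}, and $\int u/v\le C(I+\abs M)$. Since $u/v\ge\delta/w$, Lemma \ref{gap}(ii) gives, for $t\le1$,
$$\abs M=\abs{\{w\ge t\}}+\abs{\{w<t\}}\le C/t+Ct(I+\abs M).$$
A small fixed $t$ yields $\abs M\le CI$.
\end{proof}

\section{A weighted estimate and its consequences}

In this section and the next, $n\in\{6,7\}$. A \emph{pair} is $(y,r)$ with $y\in\bar M$ and $r\in\{1,4^{-1},4^{-2},\dots\}$. A family of pairs is \emph{separated} if distinct members with the same radius $r$ have centres at distance at least $r$. The \emph{size} of a set of pairs is the supremum of the cardinalities of its separated subfamilies. Size is subadditive. It grows by at most a bounded factor if we allow radii to change by a bounded factor and centres to move by a bounded multiple of the radius. Define
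$$E(y,r)=r^{5-n}\int_{B_r(y)\cap\{ur\ge1\}}\frac{u^5}v.$$

\begin{prop}\label{heavy}
Every separated family $(y_1,r_1),\dots,(y_k,r_k)$ satisfies
$$\sum_{i=1}^kE(y_i,r_i)\le C(k+I).$$
\end{prop}

\begin{proof}
Let $P=29/4$, so that $5<n<P$. For a large $L\ge L_0$ put
$$\sigma_i=r_i+\frac{d(\cdot,y_i)}{4L},\qquad\omega_i=r_i^{P-n}u^5\min\{u,\sigma_i^{-1}\}^{P-5},\qquad\omega=\max_i\omega_i.$$
Then $\omega\le u^n$. Almost everywhere, $\abs{\nabla\log\omega-pX}\le u/L$ with $p\in\{5,P\}$. The value $p=P$ occurs only where $\omega=\omega_i$ and $u\sigma_i\le1$ for some $i$.

On the domain of integration of $E(y_i,r_i)$ we have $\omega\ge cr_i^{5-n}u^5$. A point lies in boundedly many of these domains for each radius, and the numbers $r^{5-n}$ form a geometric sequence. Hence $\sum E(y_i,r_i)\le C\int\omega/v$. We estimate this integral in two steps.

\emph{Step 1: removing the factor $1/v$.} Let $f^2=\omega u^{-2}$ and $\Psi=f^2(1/v-1)$. On $\{v<1\}$,
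$$\nabla\Psi=\Psi\big((p-3)X-Y+O(u/L)\big)-f^2(X+Y).$$
Add $1+2\eps$ times \eqref{weak} to \eqref{simons}. This gives
$$\int\hin{\nabla\Psi}{X-(1+2\eps)Y}+\Psi\Big((\beta-1)\abs X^2+\abs Y^2+\frac\eps2u^2\Big)\le C\int\Psi.$$
The last term of $\nabla\Psi$ contributes at least $-2f^2\abs X^2$. Up to errors $O(\eps)$ in its coefficients, the quadratic form in $X,Y$ that multiplies $\Psi$ is
$$(p-4+\beta)\abs X^2-(p-2)\hin XY+2\abs Y^2.$$
It is positive definite precisely when $(p-6)^2<8\beta=32/15$. This holds for both $p=5$ and $p=P$. For small $\eps$ and then large $L$, we obtain
$$\int\Psi u^2\le C\int\big(f^2\abs X^2+\Psi\big).$$
Combining this with Lemma \ref{ssy} and $\omega\le u^n$, we find
\begin{equation}\label{step1}
\int\frac\omega v\le C\int_{\{p=P\}}\omega u^{-2}\abs X^2+C\int\frac\omega{u^2v}+CI.
\end{equation}

\emph{Step 2: absorption.} Let $\theta>0$ be small. By Proposition \ref{low}, the second integral on the right is at most $\theta\int\omega/v+C(\theta)I$. For the first, apply \eqref{ssy1} to
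$$\omega'=\max_i\frac{\omega_i}{\max\{1,u\sigma_i\}}.$$
Its exponents are $4$ and $P$, and it equals $\omega$ on $\{p=P\}$. So the first integral is at most $C\int\omega'$. Pointwise,
$$\omega'\le\theta\,\frac\omega v+\sum_i\omega_i\mathbf 1_{D_i},\qquad D_i=\{u\sigma_i\le1/\theta,\ v\ge\theta\}.$$
The set $D_i\cap\{t\le u<2t\}$ is empty unless $tr_i\le1/\theta$. It lies in a ball of radius $4L/(\theta t)$, and $w\ge\theta\delta/(2t)$ on it. So its area is at most $C(\theta)t^{-n}$. Summing over dyadic $t$,
$$\int_{D_i}\omega_i\le C(\theta)\sum_{tr_i\le1/\theta}(tr_i)^{P-n}\le C(\theta).$$
For small $\theta$, \eqref{step1} now gives $\int\omega/v\le C(k+I)$.
\end{proof}

Fix $\Lambda$ equal to twice the constant in Proposition \ref{heavy}. The pairs with $E>\Lambda$ then form a set of size at most $I$. Let $K$ be a power of $4$. We call $(y,r)$ \emph{$K$-good} if
\begin{itemize}
\item $Kr\le1$, and $E(y,4^jr)\le\Lambda$ whenever $1\le4^j\le K$;
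\item $M$ is stable in $B_{Kr}(y)\setminus\overline B_{r/K}(y')$ for some $y'\in\bar M$.
\end{itemize}

\begin{cor}\label{good}
The pairs that are not $K$-good form a set of size at most $C(K)I$.
\end{cor}

\begin{proof}
It remains to count a finite separated family for which the second condition fails. We may assume that $Kr$ is small. Use finitely many charts, with finitely many shifted dyadic grids in each, so that every $B_{Kr}(y)$ lies in a dyadic cube of comparable diameter. After keeping a fraction $1/C(K)$ of the family, we may assume that these cubes are distinct and belong to one grid. We may also assume that any one of them strictly inside the cube of $(y,r)$ has diameter less than $r/K$.

The cubes form a forest under inclusion, and at least half of them have at most one child. From the interior of each such cube remove the closure of its child. The resulting sets are disjoint, and $M$ is unstable in each of them.
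\end{proof}

\section{Bounding the number of sheets}

The next lemma needs no area bound. It is a variant of the De Giorgi arguments of Bellettini \cite{Bel} and Hong-Li-Wang \cite{HLW}.

\begin{lem}\label{epsreg}
There is $\eps_0>0$ with the following property. If $r\le1$, $M$ is stable in $B_r(y)$, and $\int_{B_r(y)\cap\{ur>1\}}u^2\le\eps_0r^{n-2}$, then $ur\le2$ on $B_{r/2}(y)$.
\end{lem}

\begin{proof}
Rescale lengths by $1/r$ and replace $u$ by $ru$. This preserves \eqref{stab}, \eqref{simons0} and \eqref{sob}. For $k\in[1,2]$ let $f=(u-k)_+$ and $h=f^{3/2}u^{-1/2}$, and let $\zeta$ be a cutoff function. Test \eqref{simons0} with $\zeta^2f/u$, test \eqref{stab} with $\zeta f$, and add:
$$\beta\int\frac fu\abs{\nabla f}^2\zeta^2\le\int f^2\abs{\nabla\zeta}^2+Cu^2f\zeta^2.$$
We have $\abs{\nabla h}^2\le\frac94(f/u)\abs{\nabla f}^2$, and $u^2f\le\theta u^2h^2+C(\theta)\mathbf 1_{\{u>k\}}$ for every $\theta>0$. Using \eqref{stab} for $\zeta h$ to absorb, and then \eqref{sob}, we get
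$$\norm{\zeta h}_{2^*}^2\le C\int_{\{u>k\}}u^2(\zeta^2+\abs{\nabla\zeta}^2).$$
Let $a_j$ be the integral of $u^2$ over the part of $\{u>2-2^{-j}\}$ in the ball of radius $(1+2^{-j})/2$. Then $a_{j+1}\le C^{j+1}a_j^{n/(n-2)}$, so $a_j\to0$ if $a_0$ is small.
\end{proof}

Call a $1$-Lipschitz function $\rho:\R^{n+1}\to[0,\infty)$ \emph{admissible} if, for some $C$ and all $R\ge1$ and $0<r\le R$, the set $\{\rho<r\}\cap B_R$ is covered by $C(R/r)^{n-5}$ balls of radius $r$. Its zero set has dimension at most $n-5$.

Given a compact set $F$ and a small $\tau$, cover $F\cap\{\rho<\tau\}$ by $C\tau^{5-n}$ balls $B_\tau(y_j)$ that meet it. Put
$$\Phi_{F,\tau}(x)=\sum_j\Big(\frac{2\tau^2}{\tau^2+\abs{x-y_j}^2}\Big)^{(n-2)/2}.$$
The Hessian of this function has nonpositive trace on every $n$-plane. The function is at least $1$ on $F\cap\{\rho<\tau\}$, and is $O(\tau^3)$ at a fixed distance from that set.

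The following half-space theorem uses the gradient of a harmonic function as a test function, as in Cao-Shen-Zhu \cite{CSZ}.

\begin{prop}\label{half}
Let $\rho$ be admissible. Let $\Gamma^n\to\{\rho>0\}$ be a connected two-sided stable minimal immersion with $\abs A\le1/\rho$, complete for the metric $\rho^{-2}g_\Gamma$. If its image lies in a half-space, then $\Gamma$ is totally geodesic.
\end{prop}

\begin{proof}
We write $\Gamma\cap B$ for the preimage of $B$. Its area is not assumed to be finite. Let $\mathcal W$ be the closure in $W^{1,2}(\Gamma)$ of the compactly supported functions. For $\phi\in\mathcal W$ with $0\le\phi\le1$, set
$$J_t(\phi)=\int_{\Gamma\cap B_t}\abs{\nabla\phi}^2+\mathbf 1_{\{0<\phi<1\}}.$$

\emph{Step 1: $\Gamma$ has no small necks.} We claim that if $J_1(\phi)\le c(n)$, then there is a union $\Omega$ of components of $\Gamma\cap B_{1/2}$ that is stationary in $B_{1/2}$ and satisfies
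\begin{equation}\label{cut}
\int_{\Gamma\cap B_{1/2}}(\phi-\mathbf 1_\Omega)^2\le C(n)J_1(\phi).
\end{equation}

Let $1/2\le s<t\le1$ and $J=J_t(\phi)\le1$. Let $h$ minimize the Dirichlet integral in $\phi+W^{1,2}_0(\Gamma\cap B_t)$. Then $0\le h\le1$. The Poincar\'e inequality that follows from $\Delta\abs x^2=2n$ gives $\norm{h-\phi}_2^2\le CJ$. Hence $T=\{1/4<h<3/4\}\cap B_t$ has area at most $CJ$. Since $Ric_\Gamma\ge-\frac{n-1}n\abs A^2$, Bochner's formula and stability give
$$\int\big|\nabla(\zeta\abs{\nabla h})\big|^2\le n\int\abs{\nabla h}^2\abs{\nabla\zeta}^2$$
for $\zeta$ with compact support in $\Gamma\cap B_t$. By the Michael-Simon inequality,
\begin{equation}\label{rh}
\big\|\zeta\abs{\nabla h}\big\|_{2^*}^2\le C\int\abs{\nabla h}^2\abs{\nabla\zeta}^2.
\end{equation}

We extend \eqref{rh} to ambient functions $\zeta\ge0$ with compact support in $B_t$. For these, $\zeta h$ is an admissible test function, so $\int h^2\Delta\zeta\ge0$. The usual radial choices of $\zeta$ give $\int_{B_\tau(y)}h^2=O(\tau^n)$, locally uniformly in $y\in B_t$. By Caccioppoli's inequality, $\int_{B_\tau(y)}\abs{\nabla h}^2=O(\tau^{n-2})$. Cutting off the set $\{\rho<\tau\}$ in \eqref{rh} therefore costs
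$$O(\tau^{-2}\cdot\tau^{5-n}\cdot\tau^{n-2})=O(\tau).$$
For fixed $\tau$, cutting off at infinity costs nothing, by completeness and because $\nabla h\in L^2$. This gives the extension.

Now put $\phi'=\min\{1,(3h-1)_+\}$. H\"older's inequality on $T$ and \eqref{rh} bound the Dirichlet integral of $h$ on $T\cap B_{(s+t)/2}$ by $C(t-s)^{-2}J^{1+2/n}$. Apply the Sobolev inequality to an ambient cutoff times a function of $h$ that equals $1$ on $[1/3,2/3]$ and vanishes outside $(1/4,3/4)$. This bounds the area of $\{0<\phi'<1\}\cap B_s$ by $C((t-s)^{-2}J)^{n/(n-2)}$. Altogether,
$$J_s(\phi')\le C(t-s)^{-3}J^{1+2/n},\qquad\int_{\Gamma\cap B_t}(\phi'-\phi)^2\le CJ.$$
Iterate with radii $(1+2^{-j})/2$. The energies decay superexponentially, so the functions $\phi_j$ converge in $W^{1,2}(\Gamma\cap B_{1/2})$ to a locally constant indicator function $\mathbf 1_\Omega$ satisfying \eqref{cut}. For an ambient vector field $\Xi$ supported in $B_{1/2}$, we have $\int\phi_j^2\operatorname{div}_\Gamma\Xi=-\int\hin\Xi{\nabla\phi_j^2}\to0$. So $\Omega$ is stationary.

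\emph{Step 2: finding a low sheet.} Fix $x_0\in\Gamma$, place it at the origin, and dilate by $1/R$ with $R$ large. Call the results $\Gamma_R$ and $\rho_R$. The constant of admissibility does not change. Let $z\ge0$ be the height in the half-space, so that $z(x_0)=O(1/R)$. Put $F=\{1/5\le\abs x\le1/4\}$ and
$$f=\abs x^2-\Phi_{F,\tau}-\Phi_{\overline B_{1/4},\tau'}-\sqrt R\,z.$$
Choose $\tau$ independent of $R$, and then $\tau'$ depending on $R$, so that $f(x_0)>-1/4$. Let $U$ be the component of $\{f>-1/2\}\cap B_{1/4}$ in $\Gamma_R$ that contains $x_0$. On $U$ we have $\rho_R\ge\tau'$, so the curvature is bounded near $U$.

Suppose that $U\subset B_{1/5}$. Then small discs around a maximizing sequence for $f|_U$ subconverge to a minimal disc on which $f$ has an interior maximum. This contradicts $\Delta f\ge2n$. So $U$ contains a point $x_R$ in $F$, and there $\rho_R\ge\tau$ and $z\le R^{-1/2}$.

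\emph{Step 3: conclusion.} Along a sequence $R\to\infty$, the functions $\rho_R$ converge to an admissible $\rho_\infty$. By the strong maximum principle, the pointed limit of $(\Gamma_R,x_R)$ covers $\Pi=\{z=0,\ \rho_\infty>0\}$. This set is connected and simply connected, since its complement in the hyperplane has codimension at least $5$. Thus $\Gamma_R$ contains graphs through $x_R$ that converge smoothly to $\Pi$ on compact subsets.

The set $\{\rho_\infty=0\}$ has zero capacity in the hyperplane. So on these graphs there are functions $\phi$ with $J_1(\phi)=o(1)$ and $\int_{B_{1/2}}\phi^2\le\omega_n2^{-n}+o(1)$, equal to $1$ on a disc of fixed radius about $x_R$. Here $\omega_n$ is the volume of the unit $n$-ball. The set $\Omega$ from Step 1 contains $x_R$, hence $x_0$, and its area is at most $\omega_n2^{-n}+o(1)$. By the monotonicity formula, $\int_\Omega\abs{x^\perp}^2\abs x^{-n-2}=o(1)$. This integral is scale invariant, and after scaling back the sets $\Omega$ exhaust $\Gamma$. So $x^\perp=0$ on $\Gamma$. As $x_0$ is a smooth point, $\Gamma$ is totally geodesic.
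\end{proof}

Fix a small $\eta>0$, with $\eta<\eps_0^{5/3}\Lambda^{-2/3}$ and subject to Lemma \ref{absorb} below. It depends only on $\bar M$. Call a pair $(y,r)$ \emph{curved} if
$$\abs{B_r(y)\cap\{ur\ge1\}}\ge\eta r^n.$$

\begin{prop}\label{compact}
There are $K_0$ and $\Theta_0$ such that, if $(y,r)$ is curved and $K_0$-good, then $\Theta(y,r)\le\Theta_0$ and $(y,4r)$ is curved. If $n=6$ and $K$ is large, then no $K$-good pair is curved.
\end{prop}

\begin{proof}
Take hypersurfaces $M_i$ with curved $K_i$-good pairs $(y_i,r_i)$, where $K_i\to\infty$. Dilate by $1/r_i$ about $y_i$, replacing $u$ by $r_iu$ and $w$ by $w/r_i$. The ambient metrics converge smoothly to the Euclidean metric. We pass to subsequences freely.

The functions $\rho_i(y)=\inf_{x\in M_i}(d(x,y)+1/u(x))$ are $1$-Lipschitz, with $\rho_i(0)\le2$. Let $\rho$ be their limit. If the small balls removed in the definition of goodness converge to a point, replace $\rho$ by its minimum with the distance to that point. Put $S=\{\rho=0\}$.

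The function $\rho$ is admissible. Indeed, if $\rho_i(y)<r$, then $u(x)>1/r$ for some $x\in B_r(y)$. By Lemma \ref{epsreg}, either $B_{2r}(x)$ meets the removed ball, or
$$\int_{B_{2r}(x)\cap\{2ur>1\}}u^5\ge cr^{n-5}.$$
The covering bound follows from $E\le\Lambda$ at a radius comparable to $R$.

Consequently, every pointed limit of the $M_i$ based outside $S$ satisfies the hypotheses of Proposition \ref{half}, apart from lying in a half-space. Since the $M_i$ are embedded, no two limits cross. Where they touch, they coincide locally by the maximum principle.

\emph{Some limit $\Gamma$ has $\abs A\ge1$ at a point of $\overline B_1$.} The set $B_1\cap\{u\ge1\}$ has area at least $\eta$. The part where $u>t$ or $v<1/t$ has area at most $2\Lambda/t$. On the rest, $w\ge\delta/t^2$. By Lemma \ref{gap}(ii), this rest meets $\{\rho<\tau\}$ in area at most $C\tau^5$ when $\tau\le\delta/t^2$. Choosing $t$ large and then $\tau$ small proves the claim.

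\emph{Outside $S$, the convergence has multiplicity one.} Otherwise two sheets of $M_i$ converge to the same disc, and $w\to0$ on them. Since $E\le\Lambda$ at every large radius, $A=0$ on this disc. The corresponding pointed limit covers a hyperplane minus $S$. Then $\Gamma$ lies on one side of that hyperplane, contrary to Proposition \ref{half}. So $M_i$ converges smoothly, with multiplicity one, to a two-sided stable hypersurface $V$ that is properly embedded in $\R^{n+1}\setminus S$.

\emph{The areas are bounded near $S$ as well} (compare White \cite{Whi}). Given $y$, let $F=\{1/2\le\abs{x-y}\le1\}$ and $f=1+\abs{x-y}^2-3\Phi_{F,\tau}$. For small $\tau$ we have $f(y)>1/2$, and $f<0$ on $F\cap\{\rho<\tau\}$. Also $\Delta f\ge n$ on $M_i\cap B_1(y)$ for large $i$. Let $\zeta$ be a cutoff function between $B_{1/2}(y)$ and $B_1(y)$. Then
$$2n\int_{M_i}\zeta f_+\le-\int_{M_i}\hin{\nabla\zeta}{\nabla f_+^2}\le C\abs{M_i\cap F\cap\{\rho\ge\tau\}},$$
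which is bounded.

The proof of Lemma \ref{epsreg} now applies to $V$, with $u=\abs A$. Indeed, $\abs A\in L^5$ locally, and $V\cap\{\rho<\tau\}$ locally has area $O(\tau^5)$. So cutting off near $S$ costs $O(\tau^{-2}\tau^3)$. Applying the lemma in $B_4$, and then H\"older's inequality, we get
\begin{equation}\label{persist}
\abs{V\cap B_4\cap\{4\abs A>1\}}\ge\eps_0^{5/3}\Lambda^{-2/3}4^n>\eta4^n.
\end{equation}

Thus every sequence as above has a subsequence along which $\Theta(y_i,r_i)$ is bounded and $(y_i,4r_i)$ is curved. This proves the first assertion. Applying it repeatedly at the radii $4^jr_i$ shows that $V$ has area at most $\Theta_0R^n$ in balls of radius $R$. For $n=6$ this contradicts Theorem \ref{ss}, since $V$ is not flat.
\end{proof}

For $n=7$ we obtain cones instead. Let $C_0=C(\Theta_0)+1$, with $C(\Theta_0)$ from Theorem \ref{ss}, and let $\lambda$ be a power of $4$. Write $d_y=d(\cdot,y)$. Call $(y,r)$ \emph{conical} if $\lambda r\le1$ and
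\begin{itemize}
\item $\abs{\nabla d_y}\ge9/10$ and $u\,d_y\le C_0$ on $M\cap\{r/\lambda\le d_y\le\lambda r\}$;
\item each pair $(y,t)$ with $r/\lambda\le t\le\lambda r$ is curved and has $\Theta(y,t)\le2\Theta_0$.
\end{itemize}

\begin{lem}\label{cone}
Let $n=7$. For each $\lambda$ there is $K\ge K_0$ such that every curved $K$-good pair with $\Theta(y,Kr)-\Theta(y,r/K)\le1/K$ is conical.
\end{lem}

\begin{proof}
For a sequence of such pairs with $K\to\infty$, the limit $\overline V$ above is a cone of multiplicity one, by the monotonicity formula. By Theorem \ref{ss} and Allard's theorem, the convergence is smooth away from the vertex. By homogeneity, \eqref{persist} holds at every scale. So the pairs are eventually conical.
\end{proof}

\section{Proofs of the main theorems}

\begin{lem}\label{absorb}
Let $n\in\{6,7\}$, and let $\eta$ be small in terms of $\bar M$. Let $\chi:M\to[0,1]$ be Lipschitz with $\int\abs{\nabla\chi}^2u^{n-2}\le C'I$. Suppose that the pairs with
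$$\abs{B_r(y)\cap\{ur\ge1,\ \chi>0\}}\ge\eta r^n$$
form a set of size at most $C'I$. Then $\int\chi^2u^n\le C(1+C')I$.
\end{lem}

\begin{proof}
Take a maximal separated family of pairs. The sets $Q=B_r(y)\cap\{1\le ur<4\}$ cover $M$. Those belonging to the pairs in the statement contribute at most $C(1+C')I$, by Proposition \ref{heavy}.

For each remaining $Q$, choose a cutoff $\zeta$ equal to $1$ on $Q$, supported in $B_{2r}(y)\cap\{1/2\le ur\le8\}$, with $\abs{\nabla\zeta}\le C(u+\abs X)$. These supports have bounded overlap. With $f=\chi u^{(n-2)/2}$, H\"older's inequality gives $\int_Qu^2f^2\le C\eta^{2/n}\norm{\zeta f}_{2^*}^2$. Now use \eqref{sob}, and then \eqref{simons} with $\Psi=f^2$. The sum over these $Q$ is at most
$$C\eta^{2/n}\int\abs{\nabla f}^2+f^2(\abs X^2+u^2)\le C\eta^{2/n}\int\chi^2u^n+\abs{\nabla\chi}^2u^{n-2}.$$
For small $\eta$ the first term is absorbed.
\end{proof}

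\begin{proof}[Proof of Theorem \ref{curv}(i) and Corollary \ref{eigen}]
For $n\le5$, the bound $\int u^n\le CI$ is Proposition \ref{low}. For $n=6$, the curved pairs form a set of size at most $CI$, by Corollary \ref{good} and Proposition \ref{compact}. So Lemma \ref{absorb} applies with $\chi=1$.

The remaining assertions follow from the Cwikel-Lieb-Rozenblum bound. On a bundle of bounded rank over $M$, and for $W\ge0$, the number $k$ of nonpositive eigenvalues of $\nabla^*\nabla-W$ satisfies
\begin{equation}\label{clr}
k\le C\int(1+W)^{n/2}.
\end{equation}
We recall Rumin's argument \cite{Rum}. Choose a basis $s_i$ of the nonpositive eigenspaces that is orthonormal for the quadratic form of $D=\nabla^*\nabla+1$. Put $\varrho^2=\sum\abs{s_i}^2$, so that $k\le\int(1+W)\varrho^2$. By \eqref{sob} and Kato's inequality, the heat kernel of $D$ is at most $Ct^{-n/2}$. By Bessel's inequality, the spectral projections $\Pi_\mu$ of $D$ onto $[0,\mu]$ then satisfy $\sum\abs{\Pi_\mu s_i}^2\le C\mu^{(n-2)/2}$. Hence
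$$k=\int_0^\infty\sum_i\norm{s_i-\Pi_\mu s_i}_2^2\,d\mu\ge\int_M\int_0^\infty\big(\varrho-C\mu^{(n-2)/4}\big)_+^2d\mu=c\int\varrho^{2^*},$$
and H\"older's inequality gives \eqref{clr}.

Applied to the normal bundle, \eqref{clr} gives $\ind(M)\le C\int u^n$. Also $\abs M\ge c$ by \eqref{sob}. On $p$-forms, the Gauss equation shows that the Weitzenb\"ock operator is at least $-Cu^2$ (see \cite{CS} for the sharp form). So \eqref{clr} gives $k\le CI+C\abs M\lambda_{k,p}^{n/2}$, which is the corollary.
\end{proof}

Now let $n=7$. Put $C_1=C_0+1$. We choose $a$ large, then $\lambda$ large in terms of $a$, and then $K$ from Lemma \ref{cone}. ``Good'' means $K$-good. The ball of a curved pair $(y,r)$ contains a point where $u\ge1/r$. So if $(y',t)$ is conical and $(y,r)$ is curved with $r\le t$, then
\begin{equation}\label{trap}
d(y,y')\le\lambda t/2\quad\Longrightarrow\quad d(y,y')\le C_1\max\{r,t/\lambda\}.
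\end{equation}
Let $\mathcal F$ be the set of curved pairs $(y,r)$ for which there is no conical pair $(y',r)$ with $d(y,y')\le C_1r$.

\begin{lem}\label{count}
The set $\mathcal F$ has size at most $CI$. So does the set of curved pairs of any one radius.
\end{lem}

\begin{proof}
For a good curved pair $(y,r)$, define its \emph{parent} to be the first pair $(y,4^jr)$, $j\ge1$, that is in $\mathcal F$ or is not good. By Proposition \ref{compact}, the pairs $(y,4^jr)$ are curved, with density at most $\Theta_0$, for as long as they remain good. Among them, each member of $\mathcal F$ forces a density drop of $1/K$ over a bounded range of scales, by Lemma \ref{cone}. So after boundedly many passages to a parent, we reach a pair that is not good.

Let $(y,r)$ and $(y',r')$ be good and curved, with $r'\le r$. Suppose that their parents have the same radius $R$, and that $d(y,y')\le2R$. We show by downward induction that $d(y,y')\le2C_1t$ for $t=R,R/4,\dots,4r$. If $r<t<R$, then $(y,t)$ is curved and not in $\mathcal F$. So there is a conical pair $(y'',t)$ with $d(y,y'')\le C_1t$. By the induction hypothesis and \eqref{trap}, also $d(y',y'')\le C_1t$. This completes the induction, and gives $d(y,y')\le8C_1r$.

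If moreover $(y,r)\in\mathcal F$, then $r'=r$. Otherwise $(y',r)$ is curved and not in $\mathcal F$, so there is a conical pair $(y'',r)$ with $d(y',y'')\le C_1r$. Then \eqref{trap} gives $d(y,y'')\le C_1r$, a contradiction.

Consequently, a set of good pairs in $\mathcal F$ has size at most a constant times the size of its set of parents. The same is true for a set of good curved pairs of one radius. Both assertions now follow from Corollary \ref{good} in boundedly many steps.
\end{proof}

\begin{prop}\label{zone}
Let $n=7$. There are a set $Z\subset M$ and a function $\psi\in C^\infty(M)$ such that $\abs{\nabla\psi}\ge1/2$ on $Z$ and
$$\int_{M\setminus Z}u^7+\abs{\nabla^2\psi}^7\le CI,\qquad\abs{Z\cap\{u>t\}}\le CIt^{-7}\quad(t>0).$$
\end{prop}

\begin{proof}
Let $\mathcal C$ be a maximal separated family of conical pairs. It is finite because $u$ is bounded. To $(y,r)\in\mathcal C$ attach the small, middle and large annuli
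$$\{r/s\le d_y\le sr\}\cap M,\qquad s=a/2,\ a,\ 2a.$$
Let $Z'$ be the union of the small annuli, and $Z$ the union of the middle ones. A large annulus has area at most $Cr^7$, and $u\le C/r$ on it. Since $\mathcal C$ has at most $CI$ members of each radius, the estimate for $Z\cap\{u>t\}$ follows by summing over $r\le C/t$.

Call $(y,r)\in\mathcal C$ \emph{interior} if no pair $(y,t)$ with $a^{-2}r\le t\le a^2r$ lies in $\mathcal F$. By Lemma \ref{count}, at most $CI$ members are not interior. The large annulus of an interior member lies in $Z'$. To see this, let $x$ be in that annulus, and choose a radius $t$ with
$$2(C_1+1)t\le d_y(x)\le8(C_1+1)t.$$
The pair $(y,t)$ is curved and not in $\mathcal F$. So some $(y',t)\in\mathcal C$ has $d(y,y')\le(C_1+1)t$, and its small annulus contains $x$.

For each member of $\mathcal C$, take a function with values in $[0,1]$ that is $0$ on the small annulus, is $1$ outside the middle one, and has gradient at most $C/r$. Let $\chi$ be the minimum of these functions. Only members that are not interior contribute to $\nabla\chi$, so $\int\abs{\nabla\chi}^2u^5\le CI$.

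If $(y,r)$ is curved and not in $\mathcal F$, then $B_r(y)\cap\{\chi>0\}\subset B_{2r/a}(y')$ for some $(y',r)\in\mathcal C$. This set has area at most $2\Theta_0(2r/a)^7<\eta r^7$. Lemmas \ref{absorb} and \ref{count} now give
$$\int_{M\setminus Z}u^7\le\int\chi^2u^7\le CI.$$

Choose a smooth nondecreasing function $\sigma$ with $\sigma'=1$ on $[1/a,a]$ and $\sigma'=0$ outside $[1/(2a),2a]$. Define
$$\psi=\sum_{(y,r)\in\mathcal C}r\,\sigma(d_y/r).$$
Suppose that $x$ lies in the large annuli of both $(y,r)$ and $(y',r')$, with $r'\le r$. Applying \eqref{trap} to the curved pair $(y',r'/\lambda)$ gives $d(y,y')\le C_1r/\lambda$. Hence $r'\ge r/(8a^2)$, so the large annuli have bounded overlap. It also follows that $\abs{\nabla d_y-\nabla d_{y'}}\le1/10$ at $x$. So the gradients of the terms of $\psi$ make acute angles with one another, and $\abs{\nabla\psi}\ge9/10$ on $Z$.

Each term of $\psi$ has Hessian at most $C/r$, supported in its large annulus. Outside $Z$, only members that are not interior contribute. This gives $\int_{M\setminus Z}\abs{\nabla^2\psi}^7\le CI$.
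\end{proof}

\begin{proof}[Proof of Theorem \ref{curv}(ii)]
Combine the two estimates in Proposition \ref{zone}, using Chebyshev's inequality on $M\setminus Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We adapt the Chern-Lashof argument \cite{CL}. For $n=7$, take $Z$ and $\psi$ from Proposition \ref{zone}. For $n\le6$, take $Z=\emptyset$ and $\psi=0$. Regard $M$ as a submanifold of $\R^m$. Its second fundamental form $B$ satisfies $\abs B\le Cu$.

For $e\in\R^m$, the critical points of $f_e=\psi-\hin e\cdot$ correspond to the preimages of $e$ under the map
$$T^\perp M\to\R^m,\qquad(x,\xi)\mapsto\nabla\psi(x)+\xi.$$
The Jacobian of this map is $\abs{\det(\nabla^2\psi-\hin\xi B)}$, which equals $\abs{\det\nabla^2f_e}$ at the corresponding critical point. By Sard's theorem, almost every $f_e$ is a Morse function. If $\abs e<1/2$, then $x\notin Z$ and $\abs\xi<1/2$. The area formula gives
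$$\int_{\abs e<1/2}\#\operatorname{Crit}(f_e)\,de\le C\int_{M\setminus Z}\big(\abs{\nabla^2\psi}+u\big)^n\le CI.$$
So some Morse function $f_e$ has at most $CI$ critical points. The Morse inequalities give the bound on the Betti numbers.
\end{proof}

\appendix
\section{Two Examples}

\begin{eg}
The totally geodesic $\R P^n\subset\R P^{n+1}$ is one-sided. Its normal fields are the odd functions on $S^n$, and the least eigenvalue of $-\Delta-n$ on them is $0$. So its index is $0$, while its total Betti number is positive. The term $1$ in Theorem \ref{main} is therefore needed.
\end{eg}

\begin{eg}
Each side of the Simons cone in $\R^8$ contains a smooth area-minimizing hypersurface asymptotic to the cone \cite{BDG}. Dilate it by a small factor $s$, and intersect with the unit ball. The result is stable and has bounded area. However, $\int\abs A^7$ is comparable to $\log(1/s)$, and $\abs{\{\abs A>t\}}$ is comparable to $t^{-7}$ for $1\le t\le c/s$. So for $n=7$, local stability does not control the total curvature, and the exponent in Theorem \ref{curv}(ii) is that of this model. This is why the conical regions are treated separately in Section 6.
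\end{eg}

\end{document}
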